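# Einstein's viscosity expansion converges: analyticity of effective coefficients for hard spheres and percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the effective viscosity of an equilibrium suspension of rigid hard spheres is a convergent power series in the volume fraction at low density. Its first two coefficients are those of Einstein and of Batchelor and Green. No lower bound is imposed on the gaps between particles. More generally, the viscosity is real analytic throughout the strong spatial mixing regime of the hard-sphere gas, and throughout the subcritical regime for overlapping Poisson spheres. The same method shows that the conductivity and diffusivity of Bernoulli percolation are analytic in the entire supercritical phase, which answers a question of Gu and Zhao.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$. Write $B(x)$ for the open unit ball centred at $x$, and set $B=B(0)$, $v=|B|$. A locally finite set $\omega\subset\mathbb R^d$ defines the particle region $I(\omega)=\bigcup_{x\in\omega}B(x)$.

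Let $\mathbb S$ be the space of trace-free symmetric matrices, and fix $E\in\mathbb S$ with $|E|=1$. A *strain* is a field $Du=\frac12(\nabla u+\nabla u^t)$ with $u\in H^1_{\rm loc}$ divergence-free. A random strain is *stationary* if $w(x,\omega)=W(\omega-x)$ with $W$ square integrable.

For a stationary ergodic point process $P_z$ and $\kappa\in[0,\infty]$, set
$$
\mu_\kappa(z)=\inf\Big\{\mathbb E_z\big[(1+\kappa\mathbf 1_{I}(0))|w(0)|^2\big]:\ w\text{ a stationary strain},\ \mathbb E_z w(0)=E\Big\}.\tag{1.1}
$$
For $\kappa=\infty$ this imposes the rigidity constraint $w=0$ on $I$. The number $\mu=\mu_\infty$ is the usual effective viscosity of the suspension, relative to that of the solvent [6, 7]. Our models are isotropic, so it does not depend on $E$. The volume fraction is $\varphi(z)=P_z(0\in I)$.

**Hard spheres.** Let $O$ be a bounded box and $\xi$ a configuration outside it. Let $P^\xi_{O,z}$ be the Poisson process of intensity $z$ in $O$, conditioned on its points being at distance at least $2$ from each other and from $\xi$. *Strong spatial mixing* holds at $z$ if there are $C,c>0$ such that
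$$
\|P^\xi_{O,z}-P^{\xi'}_{O,z}\|_G\le C(1+|O|)\,e^{-c\operatorname{dist}(G,\,\xi\triangle\xi')}\tag{1.2}
$$
for all $O,\xi,\xi'$ and all Borel $G\subset O$. The norm is the total variation of the marginal on $G$.

Let $z_*$ be the supremum of those $z$ for which this property holds at every activity in $[0,z]$. For $z<z_*$ the infinite-volume Gibbs measure $P_z$ is unique, hence stationary, isotropic and ergodic. Michelen and Perkins [19] proved $2^dvz_*\ge e$. Göbel et al. [15] improved this, obtaining $8vz_*\ge11.6$ for $d=3$.

**Poisson spheres.** Here $P_z$ is the Poisson process of intensity $z$, and overlapping balls form rigid aggregates. We let $z_*$ be the percolation threshold of $I$.

### 1.2 Previous results

Einstein [8] found $\mu=1+\frac52\varphi+o(\varphi)$ for $d=3$. Proofs under weak hypotheses are in [13, 7]. Batchelor and Green [2] formally computed the next term.

Gérard-Varet and Hillairet [12] and Gérard-Varet and Mecherbet [14] justified a second-order correction for particles at mutual distance $\gtrsim\varphi^{-1/3}$. For isotropic configurations, [14] obtains the correction $\frac52\varphi^2$. Gérard-Varet [11] derived the Batchelor–Green formula when the gaps are bounded below by a constant.

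The most complete results are those of Duerinckx and Gloria [7].

- For uniformly separated particles they obtain asymptotic cluster expansions to every order, in general with logarithmic losses.
- They prove convergence when diluteness comes from random deletion or dilation of one fixed, uniformly separated process.
- When close contacts are allowed they prove Einstein's formula, with an error that amounts to $O(\varphi^{2-\epsilon})$ for hard spheres.

The hard-sphere gas has arbitrarily small gaps, and its correlations change with the density. The convergence results above therefore do not apply to it.

For uniformly elliptic scalar equations, analyticity is known under locally bounded Bernoulli perturbations [4]. For Poisson inclusions, [5] gives Gevrey regularity of order two. For supercritical Bernoulli percolation, Gu and Zhao [17] answered a question of Kozlov by proving that the conductivity is $C^\infty$. They asked whether it is analytic.

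### 1.3 New results

Analyticity at an endpoint of an interval means holomorphic extension to a full disc around that point.

**Theorem A.** *For hard spheres and for Poisson spheres, in every dimension $d\ge2$, the effective viscosity $\mu(z)$ is finite and real analytic on $[0,z_*)$. The volume fraction is analytic there and satisfies $\varphi'>0$. Hence $\mu$ is an analytic function of $\varphi$ on the corresponding interval.*

Let $\mathcal E(x_1,\dots,x_k)$ be the infimum of $\int|Du|^2$ over compactly supported divergence-free $u\in H^1$ with $E+Du=0$ on $\bigcup_iB(x_i)$.

**Theorem B.** *For hard spheres there are $C,\varphi_0>0$ such that*
$$
\mu=1+\sum_{n\ge1}b_n\varphi^n\quad(0\le\varphi<\varphi_0),\qquad |b_n|\le C^n .
$$
*Moreover,*
$$
b_1=\frac{d+2}2,\qquad b_2=\frac{d+2}2+\frac1{2v^2}\lim_{\varrho\to\infty}\int_{2<|y|<\varrho}\big(\mathcal E(0,y)-2\mathcal E(0)\big)\,dy .
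$$

For $d=3$, the first term of $b_2$ is the coefficient $\frac52$ of [14]. The whole expression is the Batchelor–Green coefficient, numerically about $5.00$ [3].

Next consider bond percolation on $\mathbb Z^d$, with $\omega_e=1$ on open edges and $\omega_e=0$ otherwise. Its effective conductivity is the subadditive limit over cubes [1, 17]
$$
\sigma(p)=\lim_{|O|\to\infty}\frac1{|O|}\,\mathbb E_p\min_{u=x_1\text{ on }\partial O}\ \sum_{e\subset O}\omega_e|\nabla u(e)|^2 .\tag{1.3}
$$

**Theorem C.** *For every $d\ge2$, the conductivity $\sigma$ is real analytic on $(p_c,1]$. So is the diffusivity of the variable-speed random walk on the infinite cluster.*

As in the works cited above, the particle statistics are prescribed. We do not study their evolution under the flow.

### 1.4 Method

We bound finite-volume approximations uniformly for complex values of the parameter, without estimating individual cluster integrals.

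Section 2 treats independent, separated, two-state modifications of a medium, with small complex probabilities. A change of variables turns their average into a small perturbation of a single Hilbert-space minimization problem. This handles all long-range interactions at once. The tensor-product representation is related to Mookerjee's augmented space [20].

Section 3 writes a dependent complex perturbation as a *positive* average of such independent modifications. Close contacts are absorbed into the modified regions. Positivity comes from Shearer's measure, known from the Lovász local lemma [24, 23].

Section 4 puts the hard-sphere gas into this framework using block dynamics, in the spirit of Ott [21] and Spinka [25]. Sections 5–7 prove the three theorems.

## 2. Complex averages of minimal energies

For a finite set $\mathcal G$, a vector $\alpha\in\mathbb C^{\mathcal G}$ and a function $f$ on $\{0,1\}^{\mathcal G}$, put
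$$
\langle f\rangle_\alpha=\sum_s f(s)\prod_{\Gamma\in\mathcal G}\alpha_\Gamma^{s_\Gamma}(1-\alpha_\Gamma)^{1-s_\Gamma}.
$$
The total variation of these weights can be exponentially large in $|\mathcal G|$. The following bound does not depend on $|\mathcal G|$.

**Lemma 2.1.** *Let $H$ be a real Hilbert space, $H_0$ a closed subspace, and $w_0\in H$. Let $Q$ and $Q_{\Gamma,j}$, for $\Gamma\in\mathcal G$ and $j\in\{0,1\}$, be bounded nonnegative quadratic forms. Set*
$$
f(s)=\inf_{w\in w_0+H_0}\Big(Q(w)+\sum_\Gamma Q_{\Gamma,s_\Gamma}(w)\Big).
$$
*Suppose that bounded linear maps $L_\Gamma:H\to H_0$ satisfy, for all $w,w'\in H$, $j\in\{0,1\}$ and $\Gamma'\ne\Gamma$:*

- **(L1)** $Q_{\Gamma,j}(w-L_\Gamma w)=0$ *and* $Q_{\Gamma,j}(L_{\Gamma'}w)=0$;
- **(L2)** $Q(L_\Gamma w,L_{\Gamma'}w')=0$;
- **(L3)** $|\alpha_\Gamma|\le\frac14$ *and* $\sum_\Gamma|\alpha_\Gamma|\,Q(L_\Gamma w)\le\frac1{100}Q(w)$.

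*Then $|\langle f\rangle_\alpha|\le2f(0)$.*

**Proof.** *Step 1: a single minimization problem.* Let $\mathbb F=\bigotimes_\Gamma\mathbb R^2$, with orthonormal basis $(e_s)$. Let $J_\Gamma$ be the rotation by $\pi/2$ in the factor $\Gamma$. For $\theta\in\mathbb R^{\mathcal G}$ put $\Theta=\exp(\sum\theta_\Gamma J_\Gamma)$. Then
$$
\Theta e_0=\sum_sc_se_s,\qquad c_s=\prod_\Gamma(\sin\theta_\Gamma)^{s_\Gamma}(\cos\theta_\Gamma)^{1-s_\Gamma}.
$$
The function $F(\theta)=\sum_sc_s^2f(s)$ is entire. It equals $\langle f\rangle_\alpha$ when $\sin^2\theta_\Gamma=\alpha_\Gamma$ for all $\Gamma$.

For $\mathbf w=\sum_s\mathbf w_s\otimes e_s\in H\otimes\mathbb F$, define
$$
\mathbf Q(\mathbf w)=\sum_sQ(\mathbf w_s),\qquad \mathbf Q_\Gamma(\mathbf w)=\sum_sQ_{\Gamma,s_\Gamma}(\mathbf w_s).
$$
Let $\mathcal A=w_0\otimes e_0+H_0\otimes\mathbb F$. Minimizing each component separately gives, for real $\theta$,
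$$
F(\theta)=\inf_{\mathbf w\in\Theta\mathcal A}\Big(\mathbf Q(\mathbf w)+\sum_\Gamma\mathbf Q_\Gamma(\mathbf w)\Big).
$$

*Step 2: change of variables.* Let
$$
\mathbf L=\sum_\Gamma\theta_\Gamma L_\Gamma\otimes J_\Gamma,\qquad A_\theta=e^{-\mathbf L}.
$$
The operators $A_\theta^{\pm1}-1$ take values in $H_0\otimes\mathbb F$, so $A_\theta$ is a bijection of $\mathcal A$. Substitute $\mathbf w=\Theta A_\theta\mathbf v$. Since $\Theta$ is orthogonal, $\mathbf Q(\mathbf w)=\mathbf Q(A_\theta\mathbf v)$.

Let $\pi_\Gamma$ be the quotient map of $H$ by the common null space of $Q_{\Gamma,0}$ and $Q_{\Gamma,1}$. By (L1), $\pi_\Gamma\mathbf L=\theta_\Gamma J_\Gamma\pi_\Gamma$. Hence
$$
\pi_\Gamma\Theta A_\theta=\exp\Big(\sum_{\Gamma'\neq\Gamma}\theta_{\Gamma'}J_{\Gamma'}\Big)\pi_\Gamma .
$$
The rotation on the right does not act on the factor $\Gamma$, so it preserves $\mathbf Q_\Gamma$. Therefore
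$$
F(\theta)=\inf_{\mathbf v\in\mathcal A}\Big(\mathbf Q(A_\theta\mathbf v)+\sum_\Gamma\mathbf Q_\Gamma(\mathbf v)\Big)\qquad(\theta\text{ real}).\tag{2.1}
$$

*Step 3: continuation.* Consider the complex polydisc $|\theta_\Gamma|<2|\alpha_\Gamma|^{1/2}$, freezing $\theta_\Gamma=0$ if $\alpha_\Gamma=0$. Extend the forms complex bilinearly, and write $|\mathbf v|_Q^2=\mathbf Q(\mathbf v,\bar{\mathbf v})$. By (L2) and (L3),
$$
|\mathbf L\mathbf v|_Q^2=\sum_\Gamma|\theta_\Gamma|^2|L_\Gamma\mathbf v|_Q^2\le\tfrac1{25}|\mathbf v|_Q^2 .
$$
Consequently
$$
|\mathbf Q(A_\theta\mathbf v,A_\theta\mathbf v')-\mathbf Q(\mathbf v,\mathbf v')|\le(e^{2/5}-1)|\mathbf v|_Q|\mathbf v'|_Q\le\tfrac12|\mathbf v|_Q|\mathbf v'|_Q .\tag{2.2}
$$

Let $\mathcal H$ be the Hilbert space obtained from the form $\mathbf Q+\sum\mathbf Q_\Gamma$ by taking the quotient by null vectors and completing. Write $(\cdot,\cdot)$ for the bilinear extension of its inner product. The difference of forms in (2.2) is represented by a holomorphic family of operators $K_\theta$ on the complexification of $\mathcal H$, with $\|K_\theta\|\le\frac12$.

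Let $\Pi$ be the orthogonal projection onto the closure of $H_0\otimes\mathbb F$. Let $\mathbf v_0$ be the element of least norm in the closure of $\mathcal A$. Then $\Pi\mathbf v_0=0$ and $\|\mathbf v_0\|^2=f(0)$. Completing the square in (2.1) gives
$$
F(\theta)=\big(\mathbf v_0,(1+K_\theta)\mathbf v_0\big)-\big(\Pi K_\theta\mathbf v_0,(1+\Pi K_\theta\Pi)^{-1}\Pi K_\theta\mathbf v_0\big)
$$
for real $\theta$ in the polydisc. Both sides are holomorphic, so the identity holds on the whole polydisc. It yields $|F|\le(\frac32+\frac12)f(0)$ there. Since $|\alpha_\Gamma|\le\frac14$, the point $\theta_\Gamma=\arcsin\sqrt{\alpha_\Gamma}$ belongs to the polydisc. ∎

## 3. Reduction to separated modifications

We call the points of $\mathbb Z^d$ *blocks* and use the $\ell^\infty$ distance between them. Write $N_k(X)$ for the set of blocks within distance $k$ of $X$. A set is *$k$-connected* if it is connected by steps of length at most $k$. In this section a configuration is any family $\omega=(\omega_b)_{b\in\mathbb Z^d}$.

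Fix an integer $\rho\ge1$. A **coding with parameters $(\varepsilon,\beta)$** consists of:

- a finite set $\mathcal V$ of blocks, and independent random *seeds* $U=(U_b)_{b\in\mathbb Z^d}$;
- complex weights $m(\eta)$ on *defects* $\eta$, which are maps from a subset $S(\eta)\subset\mathcal V$ to a fixed finite set;
- a measurable map $\Phi(U,\eta)$ with values in configurations;
- a subset of $\mathcal V$ determined by $U$, whose blocks are called *bad*. All other blocks are *good*.

We require three properties.

**(C1)** For every set $X$ of blocks, among pairs $(U,\eta)$ with $S(\eta)\cap N_\rho(X)\subset X$, the restriction $\Phi(U,\eta)|_X$ is determined by $\eta|_X$ and $U|_{N_\rho(X)}$.

**(C2)** We have $m(\emptyset)=1$, and $m(\eta\cup\eta')=m(\eta)m(\eta')$ if $\operatorname{dist}(S(\eta),S(\eta'))>\rho$. For every $S\ne\emptyset$,
$$
\sum_{S(\eta)=S}m(\eta)=0,\qquad\sum_{S(\eta)=S}|m(\eta)|\le\varepsilon^{|S|}.
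$$

**(C3)** The event that $b$ is bad depends only on $U|_{N_\rho(b)}$ and has probability at most $\beta$.

The coding *represents* the complex measure $P$ defined by
$$
P(f)=\mathbb E\sum_\eta m(\eta)f(\Phi(U,\eta)).
$$

Set $r=2\rho+10$ and $R=3r$. A *polymer* is a nonempty $R$-connected subset of $\mathcal V$. Polymers are *compatible* if their mutual distances exceed $R$. At most $C_*^n$ polymers of size $n$ contain a given block, where $C_*=(2R+1)^{2d}$. Fix $q>0$ so small that
$$
(2R+1)^d\sum_{n\ge1}(2qC_*)^n\le\tfrac14 .\tag{3.1}
$$

The next lemma is a case of Shearer's construction [24, 23]. We include the proof.

**Lemma 3.1.** *There is a random compatible family $\mathcal G$ of polymers such that, for every compatible family $\mathcal F$,*
$$
\mathbb P(\mathcal F\subset\mathcal G)=q(\mathcal F):=\prod_{\Gamma\in\mathcal F}q^{|\Gamma|}.
$$

**Proof.** For a set $\mathcal P$ of polymers, let $\Xi(\mathcal P)=\sum(-1)^{|\mathcal F|}q(\mathcal F)$, summed over compatible $\mathcal F\subset\mathcal P$. Put $x_\Gamma=(2q)^{|\Gamma|}$. By (3.1), the sum of $x_{\Gamma'}$ over polymers incompatible with $\Gamma$ is at most $|\Gamma|/4$. The corresponding product of the factors $1-x_{\Gamma'}$ is thus at least $e^{-|\Gamma|/2}\ge2^{-|\Gamma|}$.

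We show by induction on $|\mathcal P|$ that
$$
\Xi(\mathcal P)\ge(1-x_\Gamma)\,\Xi(\mathcal P\setminus\{\Gamma\})>0\qquad(\Gamma\in\mathcal P).
$$
Let $\mathcal P'$ consist of the members of $\mathcal P$ compatible with $\Gamma$. The induction hypothesis gives $\Xi(\mathcal P\setminus\{\Gamma\})\ge2^{-|\Gamma|}\Xi(\mathcal P')$. The claim then follows from the identity $\Xi(\mathcal P)=\Xi(\mathcal P\setminus\{\Gamma\})-q^{|\Gamma|}\Xi(\mathcal P')$.

Now define
$$
\mathbb P(\mathcal G=\mathcal F)=\sum_{\mathcal F'\supset\mathcal F\text{ compatible}}(-1)^{|\mathcal F'\setminus\mathcal F|}q(\mathcal F').
$$
This is $q(\mathcal F)$ times a value of $\Xi$, so it is positive. Möbius inversion gives the stated inclusion probabilities. The case $\mathcal F=\emptyset$ shows that the total mass is one. ∎

Set $\gamma=q/(2e)$ and $\beta_0=\gamma^{(2\rho+1)^d}$. Among any $n$ blocks, at least $n/(2\rho+1)^d$ are at mutual distances greater than $2\rho$. So if $\beta\le\beta_0$, then
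$$
\mathbb P(\text{all blocks of }X\text{ are bad})\le\gamma^{|X|}.\tag{3.2}
$$
In particular, the size $n_b$ of the $1$-connected component of bad blocks containing $b$ satisfies
$$
\mathbb P(n_b\ge n)\le(C_*\gamma)^n\le e^{-n}.\tag{3.3}
$$

**Proposition 3.2.** *Let $P$ be represented by a coding with $\varepsilon,\beta\le\beta_0$. On an extension of the probability space of $U$ there are a random compatible family $\mathcal G$, random complex numbers $(\alpha_\Gamma)_{\Gamma\in\mathcal G}$, and random configurations $(\omega^s)_{s\in\{0,1\}^{\mathcal G}}$, such that*
$$
P(f)=\mathbb E\,\langle f(\omega^s)\rangle_\alpha\tag{3.4}
$$
*for every bounded measurable $f$. Almost surely:*

1. *$\omega^0=\Phi(U,\emptyset)$. Outside $\bigcup_\Gamma N_{2\rho}(\Gamma)$ we have $\omega^s=\omega^0$, and on $N_{2\rho}(\Gamma)$ the configuration $\omega^s$ depends on $s$ only through $s_\Gamma$.*
2. *All blocks of $N_r(\Gamma)\setminus N_{2\rho}(\Gamma)$ are good for $U$.*
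3. *$|\alpha_\Gamma|\le\gamma^{-1}\varepsilon e^{-|\Gamma|}$.*

**Proof.** *Step 1: attach bad blocks to the defects.* Let $\operatorname{cl}_U(S)$ be the smallest set that contains $S$ and contains every bad block within distance $r$ of itself. This operation commutes with unions. The event $\operatorname{cl}_U(S)=\Gamma$ depends only on the seeds in $N_{r+\rho}(\Gamma)$. It implies that $\Gamma\setminus S$ is bad and that $N_r(\Gamma)\setminus\Gamma$ is good.

Given $(U,\eta)$, the $R$-connected components of $\operatorname{cl}_U(S(\eta))$ form a compatible family $\mathcal F$. The restriction $\eta_\Gamma$ of $\eta$ to $\Gamma\in\mathcal F$ satisfies $\operatorname{cl}_U(S(\eta_\Gamma))=\Gamma$. Conversely, every compatible family with such defects arises from exactly one $\eta$. By (C2),
$$
P(f)=\sum_{\mathcal F}\mathbb E\sum_{(\eta_\Gamma)}f\Big(\Phi\big(U,\textstyle\bigcup_\Gamma\eta_\Gamma\big)\Big)\prod_{\Gamma\in\mathcal F}m(\eta_\Gamma)\mathbf 1\{\operatorname{cl}_U(S(\eta_\Gamma))=\Gamma\}.\tag{3.5}
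$$

*Step 2: resample near each polymer.* In the term $\mathcal F$, replace the seeds in each $N_\rho(\Gamma)$ by an independent copy $U'_\Gamma$. This does not change the expectation. Since $R\ge r+2\rho$, the indicator belonging to $\Gamma$ is unaffected by the replacements near the other polymers.

Let $U^\Gamma$ denote $U$ with only the replacement near $\Gamma$. For fixed $U$, define a complex measure on pairs $y=(U'_\Gamma,\eta_\Gamma)$ by
$$
W_\Gamma(dy)=m(\eta_\Gamma)\,\mathbf 1\{\operatorname{cl}_{U^\Gamma}(S(\eta_\Gamma))=\Gamma\}\,\mathbb P(dU'_\Gamma).
$$
It has total mass zero by (C2). Whether a block of $\Gamma$ is bad for $U^\Gamma$ depends only on $U'_\Gamma$. Thus (3.2) gives, for every $U$,
$$
\|W_\Gamma\|\le\sum_{\emptyset\ne S\subset\Gamma}\varepsilon^{|S|}\gamma^{|\Gamma\setminus S|}\le\frac\varepsilon\gamma(2\gamma)^{|\Gamma|}=\frac\varepsilon\gamma\,q^{|\Gamma|}e^{-|\Gamma|}.\tag{3.6}
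$$

*Step 3: replace compatibility by a random family.* Take $\mathcal G$ from Lemma 3.1, independent of $U$. For any function $h$ of compatible families,
$$
\sum_{\mathcal F}h(\mathcal F)=\mathbb E\sum_{\mathcal F\subset\mathcal G}h(\mathcal F)/q(\mathcal F).
$$
Let $*$ denote the state "no replacement and no defect". Then (3.5) becomes
$$
P(f)=\mathbb E\int f\ d\bigotimes_{\Gamma\in\mathcal G}\big(\delta_*+q^{-|\Gamma|}W_\Gamma\big),
$$
where $f$ is evaluated at $\Phi$ with the indicated replacements and defects. Discard from $\mathcal G$ the polymers with $W_\Gamma=0$.

*Step 4: reduce to two states.* Write $q^{-|\Gamma|}W_\Gamma=\alpha_\Gamma(y)\overline W_\Gamma$, where $\overline W_\Gamma=|W_\Gamma|/\|W_\Gamma\|$ is a probability measure and $|\alpha_\Gamma(y)|=q^{-|\Gamma|}\|W_\Gamma\|$. Since $W_\Gamma$ has mass zero,
$$
\delta_*+q^{-|\Gamma|}W_\Gamma=\int\big[(1-\alpha_\Gamma(y))\delta_*+\alpha_\Gamma(y)\delta_y\big]\,\overline W_\Gamma(dy).
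$$
Given $U$ and $\mathcal G$, sample the $y_\Gamma$ independently with laws $\overline W_\Gamma$. Define $\omega^s$ by using $y_\Gamma$ when $s_\Gamma=1$ and $*$ when $s_\Gamma=0$. This gives (3.4).

Assertion 1 follows from (C1), applied to single blocks outside the sets $N_{2\rho}(\Gamma)$ and to $X=N_{2\rho}(\Gamma)$. The blocks in assertion 2 are good for $U^\Gamma$, and their status does not involve the replaced seeds. Assertion 3 is (3.6). ∎

## 4. Coding the point processes

Let $M$ be large and put $\delta=M^{-d-1}$. Identify the block $b$ with the cube $M(b+[0,1)^d)$, and write $[X]$ for the union of the cubes of a set $X$ of blocks. Let $\Lambda=[0,ML)^d$ with $L\in\mathbb N$. Let $P_{\Lambda,z}$ be $P^\emptyset_{\Lambda,z}$ for hard spheres, and the Poisson law in $\Lambda$ for Poisson spheres.

Join two centres if their distance is at most $2+\delta$, and call the components *clusters*. We declare $b$ **bad** if some cluster of $\omega^0=\Phi(U,\emptyset)$ meets both $[b]$ and the complement of $[N_1(b)]$.

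**Proposition 4.1.** *Fix $z_0\in[0,z_*)$ and $\rho=6(d+1)$. There are $C,c>0$ such that, for every large $M$, there is a complex disc $\mathbb D$ centred at $z_0$ with the following property. For every $\Lambda$ and every integer $T\ge1$ there are complex measures $P^T_{\Lambda,z}$ on configurations in $\Lambda$, holomorphic in $z\in\mathbb D$, such that:*

- *for real $z\ge0$ in $\mathbb D$, $P^T_{\Lambda,z}\to P_{\Lambda,z}$ in total variation as $T\to\infty$;*
- *each $P^T_{\Lambda,z}$ is represented by a coding, with the bad blocks above, $\mathcal V$ within one block of $\Lambda$, $\varepsilon\le Ce^{-cM}$ and $\beta\le C/M$.*

We use an elementary decomposition. Let $K^{\rm ref}$ be a Markov kernel and $K$ a complex kernel of mass one, with $\|K-K^{\rm ref}\|\le\varepsilon_0$ in total variation for every input. Then there are Markov kernels $K_0,\dots,K_3$ with
$$
K=K^{\rm ref}+\varepsilon_0\sum_{k=0}^3 i^kK_k .\tag{4.1}
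$$
To see this, take the positive and negative parts of the real and imaginary parts of $K-K^{\rm ref}$. Opposite parts have equal mass. Add a multiple of the Dirac mass at the empty configuration to each part to bring its mass to $\varepsilon_0$, and normalize.

Each Markov kernel can be realized as a measurable function of its input and a uniform random seed. Using $K_k$ in place of $K^{\rm ref}$ is called *placing the label $k$*, and has weight $\varepsilon_0i^k$.

**Proof for Poisson spheres.** The Poisson law $K^z$ on one block extends to an entire measure-valued function of $z$. Choose $\mathbb D$ so that $\|K^z-K^{z_0}\|\le\varepsilon_0=e^{-M}$ on $\mathbb D$. Let $P^T_{\Lambda,z}$ be the product of these measures, independently of $T$. Applying (4.1) in each block with $K^{\rm ref}=K^{z_0}$ gives (C1) and (C2) with $\varepsilon=4\varepsilon_0$.

By scaling, balls of a slightly larger fixed radius are still subcritical at intensity $z_0$. In a subcritical Boolean model with fixed radius, the probability of connecting a unit cube to distance $M$ decays exponentially in $M$ [18, 26]. Hence (C3) holds with $\beta\le CM^de^{-cM}$. ∎

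**Proof for hard spheres.** *Step 1: block dynamics.* For $j=0,\dots,d$, let $a_j=\frac{jM}{d+1}(1,\dots,1)$. Let $\Sigma_j$ be the union of the faces of the block grid translated by $a_j$. The update regions are the boxes
$$
O_{b,j}=\Lambda\cap\big(Mb+a_j+(1,M-1)^d\big),
$$
with $b$ in the set $\mathcal V$ of blocks within one block of $\Lambda$. The *collar* of $O=O_{b,j}$ is $\{x\in\Lambda\setminus O:\operatorname{dist}(x,O)<2\}$. It lies within distance $1$ of $\Sigma_j$, so it meets no update region with the same $j$.

An update resamples $O$ from $K^z(\xi,\cdot)=P^\xi_{O,z}$, where $\xi$ is the current configuration in the collar. A *sweep* updates all regions with $j=0$, then all those with $j=1$, and so on up to $j=d$. Let $P^T_{\Lambda,z}$ be the result of $T$ sweeps started from the empty configuration.

The normalizing constant of $K^{z_0}(\xi,\cdot)$ is at least $1$. Replacing $z_0$ by a complex $z$ changes the unnormalized measure by at most $e^{(z_0+|z-z_0|)M^d}-e^{z_0M^d}$ in total variation. We can therefore choose $\mathbb D$, independently of $\Lambda$, $O$ and $\xi$, on which $K^z$ is holomorphic and
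$$
\|K^z-K^{z_0}\|\le e^{-M}.\tag{4.2}
$$

Put $h=M/(3(d+1)^2)$, $Y_{-1}=\mathbb R^d$, and
$$
Y_j=\{x:\operatorname{dist}(x,\Sigma_l)\le(j+1)h\text{ for all }l\le j\}.
$$
Then $Y_d=\emptyset$. Indeed, among $d+1$ coordinate hyperplanes two are parallel, and parallel hyperplanes from different grids are at least $3(d+1)h$ apart.

In particular the update regions cover $\Lambda$. For real $z\ge0$, a sweep preserves $P_{\Lambda,z}$ and produces the empty configuration with probability at least $e^{-(d+1)z|\Lambda|}$ from any input. Doeblin's argument gives the convergence as $T\to\infty$.

*Step 2: a reference sweep that forgets its input.* For $O=O_{b,j}$, let $G=O\setminus Y_j$. Define $K^{\rm ref}$ in two stages, with separate seeds:

1. Sample the configuration in $G$ from the marginal of $P_{O,z_0}^{\,\xi\setminus Y_{j-1}}$.
2. Sample $O\setminus G$ from the hard-sphere law at activity $z_0$, given the new configuration in $G$ and all of $\xi$.

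A point of $\xi\cap Y_{j-1}$ is within distance $1$ of $\Sigma_j$ and within distance $jh$ of every earlier $\Sigma_l$. It is therefore at distance at least $h-1$ from $G$. So the construction respects the hard core.

The kernels $K^{\rm ref}$ and $K^{z_0}$ have the same conditional law given the configuration in $G$. By (1.2) and (4.2),
$$
\|K^z-K^{\rm ref}\|\le\varepsilon_0:=Ce^{-cM}.
$$

We claim that after round $j$ of a reference sweep, the configuration outside $Y_j$ depends only on the seeds of that sweep. This follows by induction on $j$. On $G$, the construction uses only seeds and the configuration outside $Y_{j-1}$. A point of $\Lambda\setminus Y_j$ that is not updated in round $j$ is within distance $1$ of $\Sigma_j$, so it already lies outside $Y_{j-1}$. Since $Y_d=\emptyset$, a complete reference sweep forgets its input.

*Step 3: expansion in labels.* Apply (4.1) to every update. Let $U_b$ collect the seeds of all updates with index $b$. Each round has range at most two blocks. Set $\rho_0=2(d+1)$, so that $\rho=3\rho_0$. Then Step 2 gives:

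> **(S)** The output of a sweep in $[b]$ is determined by its input, seeds and labels in $N_{\rho_0}(b)$. If that sweep has no label in $N_{\rho_0}(b)$, the output in $[b]$ is determined by those seeds alone.

Call $(b,t)$ *marked* if some update with index $b$ carries a label in sweep $t$. Call a labelling *admissible* if for each marked $(b,t)$ with $t<T$ there is a marked $(b',t+1)$ with $b'\in N_\rho(b)$.

If this condition fails at $(b,t)$, then by (S) the output of sweep $t+1$ does not depend on the values of the labels at $(b,t)$. Summing over the value of one such label gives the factor $\sum_ki^k=0$. So only admissible labellings contribute.

Let $\eta_b$ be the array of labels with index $b$, defined when there is at least one. Let $m(\eta)$ be the product of the label weights if $\eta$ is admissible, and zero otherwise. Let $\Phi(U,\eta)$ be the final configuration. These data represent $P^T_{\Lambda,z}$.

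*Step 4: verification of (C1).* Suppose $S(\eta)\cap N_\rho(X)\subset X$. We show by induction that after each sweep the configuration on $N_{2\rho_0}(X)$ is determined by $\eta|_X$ and $U|_{N_\rho(X)}$.

Let $b\in N_{2\rho_0}(X)$. All labels in $N_{\rho_0}(b)$ lie in $X$. If the current sweep has none there, use the second part of (S). Otherwise $N_{\rho_0}(b)\subset N_{2\rho_0}(X)$, and we use the first part of (S) with the induction hypothesis.

*Step 5: verification of (C2).* Multiplicativity follows from the definition of admissibility. The zero-sum property follows from $\sum_ki^k=0$.

There are at most $C^n$ admissible marked sets of size $n$ with a given spatial projection $S$. To encode such a set, record its layer $t=T$, which is a subset of $S$. Then, going down in time, record for each marked site which of its $(2\rho+1)^d$ neighbours in the preceding sweep are marked.

Each marked site has total absolute weight $(1+4\varepsilon_0)^{d+1}-1\le C\varepsilon_0$. Hence
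$$
\sum_{S(\eta)=S}|m(\eta)|\le\sum_{n\ge|S|}(C\varepsilon_0)^n\le(2C\varepsilon_0)^{|S|},
$$
uniformly in $T$.

*Step 6: verification of (C3).* Whether $b$ is bad depends on $\omega^0$ in $N_2(b)$. By (S) it depends only on the seeds in $N_\rho(b)$.

If $b$ is bad, there are centres $x\in[b]$ and $y$ with $2\le|x-y|\le2+\delta$. All centres of $\omega^0$ were created in the last reference sweep. Conditionally on the past, each sampling stage has one- and two-point densities bounded by $z_0$ and $z_0^2$. Each point of space is covered by at most $d+1$ stages. The expected number of such pairs is thus at most $C(d+1)^2z_0^2M^d\delta\le C/M$. ∎

## 5. Proof of Theorem A

For a cube $O$, let $H_0(O)=\{Du:u\in H^1_0(O),\ \operatorname{div}u=0\}$. For finite $\kappa$, put $a=1+\kappa\mathbf 1_{I(\omega)}$ and
$$
f(O,\omega)=\min_{w\in E+H_0(O)}\int_Oa|w|^2\le(1+\kappa)|O|.
$$
Let $\Lambda^+=(-2,ML+2)^d$ and $f_\Lambda(\omega)=f(\Lambda^+,\omega)$.

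### 5.1 Cutting off a strain

**Lemma 5.1.** *Let $O$ be a cube of side $\ell\ge1$ and let $0<\delta\le1$. Let $\chi\in C_c^\infty(O)$ satisfy $|\nabla^k\chi|\le C\delta^{-k}$ for $k\le2$. There is a linear map $L_\chi$ from square-integrable strains on $O$ to $H_0(O)$ such that:*

- *$L_\chi w=0$ outside $\operatorname{supp}\chi$, and $L_\chi w=w$ on every open set where $\chi=1$;*
- *$\|L_\chi w\|_{L^2}\le C\delta^{-2}\ell^2\|w\|_{L^2(O)}$;*
- *the map $w\mapsto L_\chi w-\chi w$ is compact in $L^2$.*

**Proof.** On the unit cube write $w=Du$, with $u$ orthogonal to rigid motions. Korn's inequality gives $\|u\|_{H^1}\le C\|w\|_{L^2}$. A Sobolev extension, followed by a Bogovskii correction outside the cube, extends $u$ linearly and boundedly to a divergence-free field supported in a fixed ball.

The skew-symmetric field $\psi_{ij}=\Delta^{-1}(\partial_ju_i-\partial_iu_j)$ satisfies $\operatorname{div}\psi=u$. After rescaling,
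$$
\|\nabla^k\psi\|_{L^2(O)}\le C\ell^{2-k}\|w\|_{L^2(O)}\qquad(k\le2).
$$
Set $L_\chi w=D\operatorname{div}(\chi\psi)$. The field $\operatorname{div}(\chi\psi)$ is divergence-free by skew-symmetry. The first two assertions follow from the product rule. The difference $L_\chi w-\chi w$ involves only $\psi$ and $\nabla\psi$, so Rellich's theorem gives the third. ∎

### 5.2 The infinite-volume limit

**Lemma 5.2.** *For $z\in[0,z_*)$ and finite $\kappa$, we have $P_{\Lambda,z}(f_\Lambda)/|\Lambda^+|\to\mu_\kappa(z)$ as $L\to\infty$. Moreover $\mu_\kappa(z)\uparrow\mu(z)$ as $\kappa\uparrow\infty$.*

**Proof.** For every bounded measurable local function $G$,
$$
P_{\Lambda,z}\big(G(\omega-x)\big)\to\mathbb E_zG\qquad\text{as }\operatorname{dist}(x,\Lambda^c)\to\infty.\tag{5.1}
$$
For hard spheres this follows from (1.2), by conditioning outside a large cube around $x$. For Poisson spheres it is immediate.

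*Upper bound.* Let $O_\ell=(0,\ell)^d$. Tile $\Lambda^+$, up to a boundary layer, by translates of $O_\ell$. Gluing minimizers and using (5.1) bounds the upper limit by $\ell^{-d}\mathbb E_zf(O_\ell)$.

Let $w$ be admissible in (1.1). By the ergodic theorem, $w(\ell\,\cdot)-E\rightharpoonup0$ in $L^2(O_1)$ almost surely. For $\chi\in C_c^\infty(O_1;[0,1])$, use the rescaled test field $E+L_\chi(w(\ell\,\cdot)-E)$. The compactness in Lemma 5.1 and the ergodic theorem give, almost surely,
$$
\limsup_{\ell\to\infty}\ell^{-d}f(O_\ell)\le\int_{O_1}\mathbb E_z\big[a(0)\,|E+\chi(x)(w(0)-E)|^2\big]dx .
$$
Since $\ell^{-d}f(O_\ell)\le1+\kappa$, the same bound holds for the expectations. Let $\chi\uparrow1$ and minimize over $w$.

*Lower bound.* Let $w_\Lambda$ be the minimizer, extended by $E$. It is a strain on $\mathbb R^d$. Take limits along an ultrafilter that realizes the lower limit $\underline\mu$. For bounded local $\mathbb S$-valued $G$, define
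$$
\lambda(G)=\lim\frac1{|\Lambda^+|}\,P_{\Lambda,z}\Big(\int_{\Lambda^+}w_\Lambda(x):G(\omega-x)\,dx\Big).
$$
By Cauchy–Schwarz and (5.1), $|\lambda(G)|^2\le\underline\mu\,\mathbb E_z[a(0)^{-1}|G|^2]$. Thus $\lambda(G)=\mathbb E_z[W:G]$ for some $W$ with $\mathbb E_z[a(0)|W|^2]\le\underline\mu$. Taking $G$ constant gives $\mathbb E_zW=E$.

It remains to check that $w(x,\omega)=W(\omega-x)$ is a strain. By Korn's inequality, strains form a closed subspace of $L^2_{\rm loc}$. This subspace is the common kernel of countably many functionals $w\mapsto\int\zeta_k:w$, with $\zeta_k\in L^2$ compactly supported.

For a bounded local scalar $g$, take $G(\omega)=\int\zeta_k(y)g(\omega+y)\,dy$. Every translate of $\zeta_k$ annihilates $w_\Lambda$. So only a boundary layer contributes to the integral defining $\lambda(G)$, and that contribution is $o(|\Lambda|)$ by Cauchy–Schwarz. By stationarity,
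$$
\mathbb E_z\Big[g\int\zeta_k:w\Big]=\lambda(G)=0 .
$$
Hence $w$ is almost surely a strain, and $\underline\mu\ge\mu_\kappa$.

*The rigid limit.* Clearly $\mu_\kappa$ increases with $\kappa$ and is at most $\mu$. If it stays bounded, a weak $L^2$ limit of minimizers is admissible and vanishes on $I$. Lower semicontinuity gives $\mu\le\lim\mu_\kappa$. ∎

### 5.3 The uniform complex bound

**Proposition 5.3.** *For each $z_0\in[0,z_*)$ one can fix $M$, and the corresponding disc $\mathbb D$, so that*
$$
|P^T_{\Lambda,z}(f_\Lambda)|\le C|\Lambda^+|,\qquad\big|P^T_{\Lambda,z}(|I|)\big|\le2|\Lambda^+|\qquad(z\in\mathbb D),
$$
*with $C$ independent of $T$, $L$ and $\kappa<\infty$.*

**Proof.** For large $M$, Propositions 4.1 and 3.2 apply. Fix a realization of $U$, $\mathcal G$, $\alpha$ and $(\omega^s)$. Constants denoted $C$ in Steps 1 and 2 do not depend on $M$.

*Step 1: cores.* For $\Gamma\in\mathcal G$, let $Z_\Gamma$ be the union of $[N_{2\rho}(\Gamma)]\cap\Lambda$ and all clusters of $\omega^0$ that meet $[N_{2\rho+1}(\Gamma)]$. The blocks at distance exactly $2\rho+1$ from $\Gamma$ are good, so $Z_\Gamma\subset[N_{2\rho+2}(\Gamma)]$. Define the *core* $C_\Gamma=Z_\Gamma+B$.

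A centre of $\omega^s$ outside $\bigcup Z_\Gamma$ is present for every $s$, and is at distance greater than $2+\delta$ from each $Z_\Gamma$. It follows that:

- $I(\omega^s)\cap C_\Gamma$ depends only on $s_\Gamma$; call it $I_{\Gamma,s_\Gamma}$;
- $I_{\rm out}=I(\omega^s)\setminus\bigcup C_\Gamma$ does not depend on $s$, and is at distance at least $\delta$ from all cores.

Choose a cutoff $\chi_\Gamma$ equal to $1$ on $C_\Gamma$ and supported within distance $\delta/3$ of it. These supports are disjoint and avoid $I_{\rm out}$. Each lies in a cube $O_\Gamma\subset\Lambda^+$ of side at most $CM|\Gamma|$. Let $L_\Gamma$ be the operator of Lemma 5.1 for $\chi_\Gamma$ and $O_\Gamma$.

*Step 2: application of Lemma 2.1.* Take $H_0=H_0(\Lambda^+)$, $H=\mathbb RE+H_0$, $w_0=E$, and
$$
Q(w)=\int_{\Lambda^+}|w|^2+\kappa\int_{I_{\rm out}}|w|^2,\qquad Q_{\Gamma,j}(w)=\kappa\int_{I_{\Gamma,j}}|w|^2 .
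$$
The minimum in that lemma is $f_\Lambda(\omega^s)$. Conditions (L1) and (L2) follow from the support properties.

Since $L_\Gamma w$ vanishes on $I_{\rm out}$, the quantity $Q(L_\Gamma w)$ does not involve $\kappa$. Since polymers are disjoint, a given point lies in at most $Cn^d$ cubes $O_\Gamma$ with $|\Gamma|=n$. Therefore
$$
\sum_\Gamma|\alpha_\Gamma|Q(L_\Gamma w)\le C\varepsilon\delta^{-4}M^4\sum_\Gamma e^{-|\Gamma|}|\Gamma|^4\int_{O_\Gamma}|w|^2\le C\varepsilon\delta^{-4}M^4\,Q(w).
$$
We have $\varepsilon\le Ce^{-cM}$ and $\delta=M^{-d-1}$, so (L3) holds for large $M$. Fix such an $M$. Lemma 2.1 and (3.4) give
$$
|P^T_{\Lambda,z}(f_\Lambda)|\le2\,\mathbb Ef_\Lambda(\omega^0).
$$

*Step 3: the reference energy.* For each cluster $\mathcal K$ of $\omega^0$, choose a cutoff $\chi_{\mathcal K}$ equal to $1$ on $I(\mathcal K)$ and supported within distance $\delta/3$ of it. The supports are disjoint. Apply Lemma 5.1 on a cube in $\Lambda^+$ of side at most $\operatorname{diam}\mathcal K+4$. The field $E-\sum_{\mathcal K}L_{\chi_{\mathcal K}}E$ is admissible and vanishes on $I(\omega^0)$.

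A cluster that meets a good block has diameter at most $CM$. Any other cluster meets only bad blocks, and these form a $1$-connected set. So a cluster meeting $[b]$ has diameter at most $CM(1+n_b)$. At most $CM^d$ clusters meet $[b]$. By Lemma 5.1 and (3.3),
$$
\mathbb Ef_\Lambda(\omega^0)\le C_M\sum_{[b]\subset\Lambda}\mathbb E(1+n_b)^{d+4}\le C_M|\Lambda^+| .
$$

*Step 4: the volume.* The volume of $I(\omega^s)$ is additive over the cores, so
$$
\langle|I(\omega^s)|\rangle_\alpha=|I(\omega^0)|+\sum_\Gamma\alpha_\Gamma\big(|I_{\Gamma,1}|-|I_{\Gamma,0}|\big).
$$
This has modulus at most $2|\Lambda^+|$. ∎

### 5.4 Conclusion

We use Vitali's theorem: a uniformly bounded sequence of holomorphic functions on a disc that converges on a real interval converges locally uniformly on the disc.

Shrink $\mathbb D$ so that its real points are below $z_*$. Apply the theorem to $P^T_{\Lambda,z}(f_\Lambda)/|\Lambda^+|$ three times, letting first $T\to\infty$, then $L\to\infty$, then $\kappa\to\infty$. Proposition 5.3 provides the bound. Proposition 4.1 and Lemma 5.2 identify the limits for real $z\ge0$. Thus $\mu$ is finite near $z_0$ and extends holomorphically to $\mathbb D$.

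In the same way, using (5.1), $\varphi$ extends holomorphically. In all these limits the Taylor coefficients converge.

It remains to show $\varphi'>0$. For Poisson spheres, $\varphi=1-e^{-vz}$. For hard spheres, $\varphi'(0)=v$, and
$$
z\varphi'(z)=v\lim_{L\to\infty}\operatorname{Var}_{\Lambda,z}(\#\omega)/|\Lambda^+| .
$$
Choose $c|\Lambda|$ cubes of side $5$ in $\Lambda$, at mutual distances at least $2$. Given the configuration outside them, their particle numbers are independent. Each equals $0$ with probability at least $e^{-5^dz}$. Each equals $1$ with probability at least $ze^{-5^dz}$, because the central unit cube is always available. So for $z>0$ the variance is at least $c_z|\Lambda|$. This proves Theorem A. ∎

## 6. Proof of Theorem B

Convergence of the series and the bound $|b_n|\le C^n$ follow from Theorem A at $z_0=0$. By Section 5.4 we may compute the coefficients for finite $L$ and $0<\kappa<\infty$, and then pass to the limit.

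**Step 1: finite-volume coefficients.** Put
$$
e_\Lambda(x)=f_\Lambda(\{x\})-|\Lambda^+|,\qquad e_\Lambda(x,y)=f_\Lambda(\{x,y\})-|\Lambda^+|-e_\Lambda(x)-e_\Lambda(y).
$$
Expanding the Gibbs average gives, with integrals over $\Lambda$,
$$
P_{\Lambda,z}(f_\Lambda)=|\Lambda^+|+z\!\int\! e_\Lambda(x)+z^2\Big(\frac12\iint_{|x-y|\ge2}\!e_\Lambda(x,y)-\iint_{|x-y|<2}\!e_\Lambda(x)\Big)+O(z^3).
$$
Likewise $\varphi/v=z-2^dvz^2+O(z^3)$.

We show below that $e_\Lambda(x)$ is bounded and tends to a constant $e_\kappa$ away from the boundary, and that the limit
$$
c_\kappa=\lim_{L\to\infty}\frac1{2|\Lambda|}\iint_{|x-y|\ge2}e_\Lambda(x,y)
$$
exists. It then follows that
$$
\mu_\kappa=1+e_\kappa\frac\varphi v+c_\kappa\frac{\varphi^2}{v^2}+O(\varphi^3).\tag{6.1}
$$

**Step 2: one particle.** Let $\Pi_\Lambda$ be the orthogonal projection of $L^2(\mathbb R^d;\mathbb S)$ onto $H_0(\Lambda^+)$. Let $\Pi$ be the projection onto the closure of $\bigcup_O H_0(O)$. For a set $A$ and $g\in L^2(A;\mathbb S)$, completing the square gives
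$$
\min_{h\in\operatorname{Ran}\Pi_\Lambda}\big(\|h\|^2+\kappa\|g+\mathbf 1_Ah\|^2\big)=\big(g,(\kappa^{-1}+\mathbf 1_A\Pi_\Lambda\mathbf 1_A)^{-1}g\big).\tag{6.2}
$$
The same holds for $\Pi$. Since elements of $H_0(\Lambda^+)$ have zero integral, $f_\Lambda(\omega)-|\Lambda^+|$ is (6.2) with $A=I(\omega)$ and $g=E\mathbf 1_A$.

Write $\mathbf 1_x=\mathbf 1_{B(x)}$ and
$$
t^\Lambda_x=(\kappa^{-1}+\mathbf 1_x\Pi_\Lambda\mathbf 1_x)^{-1}E\mathbf 1_x .
$$
Then $e_\Lambda(x)=(E\mathbf 1_x,t_x^\Lambda)$ and $\|t^\Lambda_x\|\le\kappa v^{1/2}$. We drop the index $\Lambda$ for the corresponding quantities defined with $\Pi$.

After recentring at $x$, the projections $\Pi_\Lambda$ converge strongly to $\Pi$ as $\operatorname{dist}(x,\Lambda^c)\to\infty$. Hence
$$
\|t_x^\Lambda-t_x\|+\|\Pi_\Lambda t^\Lambda_x-\Pi t_x\|\to0 .\tag{6.3}
$$

The operator $\Pi$ is a smooth, even, zero-homogeneous Fourier multiplier. Its symbol is a projection of rank $d-1$, so by isotropy its spherical mean is $(d-1)/\dim\mathbb S=2/(d+2)$. Eshelby's classical identity for a ball [9] therefore reads
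$$
\Pi(E\mathbf 1_{B'})=\tfrac2{d+2}E\quad\text{in }B',\qquad\text{for every ball }B'.\tag{6.4}
$$
Thus $t_x=\tau E\mathbf 1_x$, where $\tau=(\kappa^{-1}+\frac2{d+2})^{-1}$, and $e_\kappa=\tau v$. Letting $\kappa\to\infty$ gives $b_1=\frac{d+2}2$.

**Step 3: two particles.** Let $A=B(x)\cup B(y)$ with $|x-y|\ge2$. Split the operator in (6.2) into its diagonal part $\mathsf D$ and off-diagonal part $\mathsf N$. The identity
$$
(\mathsf D+\mathsf N)^{-1}=\mathsf D^{-1}-\mathsf D^{-1}\mathsf N\mathsf D^{-1}+\mathsf D^{-1}\mathsf N(\mathsf D+\mathsf N)^{-1}\mathsf N\mathsf D^{-1}
$$
gives
$$
e_\Lambda(x,y)=-2(t^\Lambda_x,\Pi_\Lambda t^\Lambda_y)+\mathcal R_\Lambda(x,y).\tag{6.5}
$$
Here $\mathcal R_\Lambda$ is (6.2) with $g=\mathbf 1_y\Pi_\Lambda t^\Lambda_x+\mathbf 1_x\Pi_\Lambda t^\Lambda_y$.

In particular $0\le\mathcal R_\Lambda\le\kappa\|g\|^2$, so
$$
\iint_{|x-y|>\varrho}\mathcal R_\Lambda\le2\kappa v\int_\Lambda\|\Pi_\Lambda t^\Lambda_x\|^2_{L^2(|\cdot-x|>\varrho-1)}\,dx .
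$$
By (6.3), this tail divided by $|\Lambda|$ vanishes as $L\to\infty$ and then $\varrho\to\infty$. At bounded distances we use strong convergence and dominated convergence. We obtain
$$
|\Lambda|^{-1}\iint_{|x-y|\ge2}\mathcal R_\Lambda\to\int_{|y|\ge2}\mathcal R(0,y)\,dy.
$$

For the first term of (6.5), note that (6.3) gives $\|\int_\Lambda t^\Lambda_xdx-\tau vE\mathbf 1_{\Lambda^+}\|^2=o(|\Lambda|)$. Also $\Pi_\Lambda(E\mathbf 1_{\Lambda^+})=0$. Hence
$$
\iint_{\Lambda^2}(t^\Lambda_x,\Pi_\Lambda t^\Lambda_y)=\Big\|\Pi_\Lambda\int_\Lambda t_x^\Lambda\,dx\Big\|^2=o(|\Lambda|).
$$
So the integral over $|x-y|\ge2$ may be replaced by minus the integral over $|x-y|<2$. This gives
$$
c_\kappa=\int_{|y|<2}(t_0,\Pi t_y)\,dy+\frac12\int_{|y|\ge2}\mathcal R(0,y)\,dy .\tag{6.6}
$$

For $\varrho\ge2$, the function $\int_{|y|<\varrho}\mathbf 1_y\,dy$ is radial, nonincreasing and equal to $v$ on $B$. Applying (6.4) to its level sets gives
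$$
\int_{|y|<\varrho}(t_0,\Pi t_y)\,dy=\tfrac2{d+2}\tau^2v^2.\tag{6.7}
$$
This does not depend on $\varrho$. By (6.5), $\mathcal R(0,\cdot)$ and $e(0,\cdot)$ therefore have the same integral over every annulus $2<|y|<\varrho$.

**Step 4: the rigid limit.** As $\kappa\to\infty$, the one- and two-particle energies increase to their rigid values. Thus $e(0,y)\to\mathcal E(0,y)-2\mathcal E(0)$. The convergence is bounded on bounded sets of $y$, as one sees from a test field that is rigid on a large ball.

For $|y|\ge3$, apply Lemma 5.1 near each of the two balls to build $h$ in (6.2) with $h=-g$ on $A$. This gives
$$
\mathcal R(0,y)\le C\|\Pi t_0\|^2_{L^2(y+(-2,2)^d)}+C\|\Pi t_0\|^2_{L^2(-y+(-2,2)^d)} .
$$
Since $\tau\le\frac{d+2}2$, we have an integrable majorant independent of $\kappa$. Passing to the limit in (6.1), (6.6) and (6.7) gives the formula for $b_2$. ∎

## 7. Proof of Theorem C

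Fix $p_0\in(p_c,1]$ and a large even $M$. Blocks are now the vertex sets $[b]=Mb+\{0,\dots,M-1\}^d$. The edge $\{x,x+e_i\}$ is assigned to the block containing $x$. We take $\rho=5$, so $r=20$ and $R=60$.

Let $\Lambda$ be a cube of $L^d$ blocks, and let $\Lambda^+$ be its enlargement by $30$ blocks on each side. Under $P_{\Lambda,p}$, the edges assigned to $\Lambda$ are Bernoulli$(p)$ and all other edges are open. Let $f_\Lambda\le|\Lambda^+|$ be the minimum in (1.3) for $O=\Lambda^+$.

For real $p\in[0,1]$,
$$
P_{\Lambda,p}(f_\Lambda)/|\Lambda^+|\to\sigma(p)\qquad(L\to\infty).\tag{7.1}
$$
The lower bound follows from monotonicity in the conductances. The upper bound follows by extending the minimizer on $\Lambda$ by $x_1$. The left side of (7.1) is a polynomial in $p$. By Vitali's theorem it suffices to bound it on a fixed complex disc around $p_0$.

**Step 1: the coding.** For every $b\in\mathbb Z^d$, let $U_b$ be a Bernoulli$(p_0)$ sample of its edges. A defect at a block of $\Lambda$ is a replacement edge configuration $\eta_b$, with weight $P_p(\eta_b)-P_{p_0}(\eta_b)$. Weights multiply over blocks. The map $\Phi$ uses $\eta_b$ at defects, uses $U_b$ at the other blocks of $\Lambda$, and opens all remaining edges.

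These data represent $P_{\Lambda,p}$ and satisfy (C1) and (C2). For fixed $M$, we have $\varepsilon\to0$ as $p\to p_0$ in $\mathbb C$.

**Step 2: good blocks.** Call a vertex *deep* if an open path joins it to a vertex at $\ell^\infty$ distance $M/2$. Declare $b$ good if, in $\omega^0$, the block $[b]$ contains a deep vertex and all deep vertices of $[N_3(b)]$ are joined by open paths in $[N_5(b)]$. This depends only on the seeds in $N_5(b)$. Bad blocks lie in the set $\mathcal V$ of blocks within distance $5$ of $\Lambda$.

We use a standard fact [22; 16, Section 7.4]: for $p_0>p_c$, with probability tending to one as $M\to\infty$, a cube of side $11M$ contains exactly one open cluster of diameter at least $M/2$. Also, a given block meets the infinite cluster with probability tending to one. So, with probability tending to one, the unmodified configuration $U$ has the following property: every block of $N_4(b)$ contains a deep vertex, and all deep vertices of $[N_4(b)]$ are joined in $[N_5(b)]$.

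On this event $b$ is good. Indeed, $\omega^0\ge U$. A path showing that $x\in[N_3(b)]$ is deep for $\omega^0$ can be taken inside $[N_4(b)]$. Either it is open for $U$, or it visits a fully open block of $N_4(b)$. In both cases $x$ is joined within $[N_4(b)]$ to a vertex that is deep for $U$.

We can therefore fix $M$ so that (C3) holds with $\beta\le\beta_0$, uniformly in $\Lambda$.

**Step 3: the quadratic forms.** For $p$ close to $p_0$, apply Proposition 3.2 and fix a realization. Call the edges assigned to $N_{10}(\Gamma)$ the *variable edges* of $\Gamma$.

Let $H_0$ be the space of gradients of functions supported in the interior of $\Lambda^+$. Let $w_0=\nabla x_1$ and $H=\mathbb Rw_0+H_0$. Let $Q_{\Gamma,j}(w)$ be the sum of $\omega^s_ew(e)^2$ over the variable edges of $\Gamma$, with $s_\Gamma=j$. Let $Q(w)$ be the sum of $\omega_e^0w(e)^2$ over the edges of $\Lambda^+$ that are variable for no polymer.

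**Step 4: the operators $L_\Gamma$.** Let $J$ be the set of blocks at distance exactly $17$ from $\Gamma$. They are good. Let $Z$ be the union of $[N_{17}(\Gamma)]$ and the open $\omega^0$-clusters of the non-deep vertices of $[J]$. Then $Z\subset[N_{18}(\Gamma)]$.

A *cut edge* is an edge $e=(x,y)$ with $x\in Z$ and $y\notin Z$. Its endpoint $x$ is within distance $M/2$ of some block $b(e)\in J$. When $x\in[J]$, choose $b(e)$ to be the block containing $x$. By the definition of $Z$, if $e$ is open then $x\in[J]$ and $x$ is deep.

Choose one deep vertex in each $3$-connected component of $J$. Let $x_e$ be the vertex chosen in the component of $b(e)$. Two cut edges on the same unit square have their blocks $b(e)$ within distance $3$, so they have the same $x_e$.

For $w=\nabla u\in H$, define an antisymmetric edge field by
$$
L_\Gamma w(x,y)=\begin{cases}u(y)-u(x),&x,y\in Z,\\ u(x_e)-u(x),&e=(x,y)\text{ a cut edge},\\ 0,&x,y\notin Z.\end{cases}
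$$
On each unit square this equals $\nabla(\mathbf 1_Z(u-c))$ for some constant $c$. It is therefore a gradient on $\mathbb Z^d$. It vanishes outside $[N_{19}(\Gamma)]$. Since $d\ge2$, the complement of the interior of $\Lambda^+$ is connected, so the potential is constant there. Hence $L_\Gamma w\in H_0$. Conditions (L1) and (L2) follow from the support properties.

**Step 5: the bound.** Let $e=(x,y)$ be an open cut edge. Chaining through the good blocks of $J$ joins $x$ to $x_e$ by an open path in $[N_5(J)]$. The blocks of $N_5(J)$ are at distance between $12$ and $22$ from $\Gamma$, so this path uses no variable edge.

Both the length of the path and the number of cut edges are at most $C_M|\Gamma|$. Cauchy–Schwarz gives
$$
Q(L_\Gamma w)\le C_M|\Gamma|^2\sum_{\substack{e\subset[N_{22}(\Gamma)]\\ e\text{ not variable}}}\omega^0_e\,w(e)^2 .
$$
The sets $N_{22}(\Gamma)$ are disjoint, so
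$$
\sum_\Gamma|\alpha_\Gamma|Q(L_\Gamma w)\le C_M\,\varepsilon\,Q(w).
$$
Thus (L3) holds on a complex disc around $p_0$ that does not depend on $\Lambda$. On this disc, Lemma 2.1 and (3.4) give $|P_{\Lambda,p}(f_\Lambda)|\le2|\Lambda^+|$. Hence $\sigma$ is analytic at $p_0$.

Finally, the limiting variance of the variable-speed walk is $2\sigma(p)/\theta(p)$, where $\theta$ is the density of the infinite cluster; see [17, Section 1.2]. The function $\theta$ is positive on $(p_c,1]$, and it is analytic there by Georgakopoulos and Panagiotis [10]. So the diffusivity is analytic as well. ∎
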